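\documentclass[a4paper,oneside,11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}

\newtheorem{de}{Definition}[section]
\newtheorem{theo}[de]{Theorem}
\newtheorem{prop}[de]{Proposition}
\newtheorem{lemma}[de]{Lemma}
\newtheorem{cor}[de]{Corollary}

\newcommand{\Out}{\mathrm{Out}}
\newcommand{\FF}{\mathrm{FF}}
\newcommand{\str}{\mathrm{str}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\E}{\mathbb{E}}

\title{A central limit theorem for $\Out(F_N)$ without irreducibility}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a central limit theorem for the length of a conjugacy class of $F_N$ under a random walk on $\Out(F_N)$, assuming only that the walk has a finite second moment and that the class grows exponentially. Nothing is assumed about the subgroup generated by the walk. The limit need not be Gaussian: it is a Brownian last passage time on a finite poset of attracting laminations. The same holds for the displacement in outer space. All finite posets and all nondegenerate covariances occur. In particular, the law of the largest eigenvalue of a $d\times d$ GUE matrix is a limit law on $\Out(F_{2d})$.
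\end{abstract}

\tableofcontents

\section*{Introduction}

Limit theorems for products of random matrices are usually stated for irreducible groups. The law of large numbers survives without this hypothesis, in the form found by Furstenberg--Kifer \cite{FK83} and Hennion \cite{Hen84}: every vector has a deterministic growth rate, which can be read from an invariant filtration. The central limit theorem is more sensitive. Benoist--Quint \cite{BQ16} proved it under a second moment condition when the Zariski closure is reductive, and the limit can already fail to be Gaussian in that case.

Let now $\mu$ be a probability measure on $\Out(F_N)$, with $N\ge2$, and let $\Phi_n=\psi_n\cdots\psi_1$ be a product of independent elements of law $\mu$. Write $\|g\|$ for the cyclically reduced length of $g\in F_N$, and $d$ for the Lipschitz metric on outer space, with basepoint $o$. Horbez \cite{Hor16} proved that if $d(\psi_1.o,o)$ is integrable, then for every $g\neq1$ the limit
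$$\lambda(g)=\lim_{n\to\infty}\frac1n\log\|\Phi_n(g)\|$$
exists almost surely and is deterministic. This requires no hypothesis on the group $H$ generated by the support of $\mu$. In \cite{Hor18}, he showed that the fluctuations are Gaussian when $\mu$ has a finite second moment, $g$ is primitive and $\mu$ is nonelementary; in particular, no proper free factor may have a finite $H$-orbit. Choi \cite{ChoI,ChoIII} later obtained further limit laws for nonelementary walks, using the contracting axes of fully irreducible automorphisms. These methods do not apply to reducible groups, such as $\mathrm{Aut}(F_{N-1})\subseteq\Out(F_N)$, which contain no fully irreducible element. In this paper we determine the fluctuations around every positive exponent $\lambda(g)$, for every $H$.

\paragraph*{Central limit theorem.} Let $(P,\preceq)$ be a nonempty finite poset, and let $f=(f_p)_{p\in P}$ be a family of real functions of time. The \emph{last passage time} of $f$ between $s$ and $t$ is
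$$W_P(f;s,t):=\max\sum_{j=1}^k\big(f_{p_j}(t_j)-f_{p_j}(t_{j-1})\big),$$
where the maximum is over all chains $p_1\succ\dots\succ p_k$ and all times $s=t_0\le\dots\le t_k=t$.

\begin{theo}\label{main}
Let $\mu$ be a probability measure on $\Out(F_N)$ with finite second moment with respect to $d$, and let $g\in F_N$ satisfy $\lambda(g)>0$. Then there are a poset $P$ with at most $N-1$ elements and a centered, possibly degenerate, Brownian motion $B$ in $\mathbb{R}^P$ such that
$$\left(\frac{\log\|\Phi_{\lfloor nt\rfloor}(g)\|-nt\lambda(g)}{\sqrt n}\right)_{t\in[0,1]}\longrightarrow\big(W_P(B;0,t)\big)_{t\in[0,1]}$$
in law. The same statement holds for $d(\Phi_n.o,o)$, centered by its drift, whenever the drift is positive.
\end{theo}

Since $W_P(B;0,1)\ge B_p(1)$ for all $p$, the limit is a centered Gaussian law exactly when all coordinates of $B$ coincide, and it has positive mean otherwise. If no proper free factor has a finite $H$-orbit, then the poset of the displacement is a single point, and one recovers the known Gaussian limit. The theorem also applies to all subgroups of mapping class groups of surfaces with nonempty boundary, acting on the fundamental group. We do not treat the case $\lambda(g)=0$.

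The description of the limit is sharp in the following sense.

\begin{theo}\label{real}
Let $P$ be a nonempty finite poset, and let $\Sigma$ be a positive definite symmetric matrix indexed by $P$. There are a finitely supported measure on $\Out(F_{2|P|})$ and a primitive element $g$ for which the limit in Theorem \ref{main} is $W_P(B;0,\cdot)$, where $B$ has covariance $\Sigma$.
\end{theo}

When $P$ is a chain of $d$ elements and $\Sigma$ is the identity, $W_P(B;0,1)$ is distributed as the largest eigenvalue of a $d\times d$ GUE matrix \cite{Bar01,GTW01}.

\paragraph*{Strategy of proofs.} Our model is the growth of a single automorphism. Levitt \cite{Lev09} proved that conjugacy classes then grow like $n^m\theta^n$, where $m$ is governed by chains of nested attracting laminations with the same expansion factor $\theta$. We prove a random counterpart, Theorem \ref{formula}, in which a chain of laminations with the same exponent produces a last passage time instead of a polynomial factor.

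We first decompose $F_N$ along $H$-invariant free factors. The walk induces a walk on each of the resulting free products, and we show that the logarithm of its relative norm is close to an additive process $S_p$, up to an error $o(\sqrt n)$. For nonnegative block triangular matrices, a last passage formula would follow by expanding the product. In a free group, the difficulty is to decide which cancellations occur. We attach a lamination $\Lambda_p$ to each piece with top exponent, and declare that $q\preceq p$ if $\Lambda_q$ lies in the closure of the forward orbit of $\Lambda_p$. The upper bound rests on two facts. First, the image of a short word under a typical long product is covered by few leaf segments and few words from smaller factors. Second, words that avoid one fixed segment of $\Lambda_q$ do not grow in the piece $q$. For the lower bound, we show that if $q\prec p$, then near any prescribed time the words produced by $p$ give birth to a proportional number of segments of $\Lambda_q$, which are never cancelled afterwards.

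We rely on the description of relative free factor graphs by Guirardel--Horbez \cite{GH22}, on the weak attraction theory of Handel--Mosher \cite{HM20}, and on Gou\"ezel's estimates \cite{Gou22}. The use of long leaf segments and Whitehead graphs comes from Bestvina--Feighn--Handel \cite{BFH97}. Deducing a central limit theorem from an $L^2$ bound on the defect of additivity is an idea of Mathieu--Sisto \cite{MS20}, and bounding this defect from both sides at once is an idea of Choi \cite{ChoI}. The passage from displacement to conjugacy classes adapts the study of stationary measures in \cite{Hor16}.

\paragraph*{Structure of the paper.} Section \ref{s1} introduces the decomposition and the pseudo-orbits used to follow subwords. Section \ref{s2} contains three deterministic lemmas on automorphisms of free products, and Section \ref{s3} applies them to the walk on one piece. We prove the last passage formula in Section \ref{s4}, and Theorems \ref{main} and \ref{real} in Section \ref{s5}.

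\section{Invariant free factors and pseudo-orbits}\label{s1}

\subsection{Notations and conventions}

\paragraph*{Norms.} Let $F=F_N$. Elements of $F$ are identified with reduced words in a basis, and $|w|$ is the word length. For $\Phi\in\Out(F)$, let $\|\Phi\|=\sup_{g\ne1}\|\Phi(g)\|/\|g\|$. Changing the basis changes $\log\|\Phi\|$ by a bounded amount, and $\log\|\Phi\|-d(\Phi.o,o)$ is bounded. The letter $C$ denotes constants that may vary from line to line. Every $\Phi$ has a representative sending letters to words of length at most $C\|\Phi\|$, and $\log\|\Phi^{-1}\|\le C\log\|\Phi\|+C$ by \cite{AKB12}. We will often use \emph{bounded cancellation} \cite{Coo87}: if an automorphism sends letters to words of length at most $K$, then it maps every geodesic of the Cayley tree into the $NK$-neighborhood of the geodesic joining the images of its endpoints.

\paragraph*{Random walks.} The measure $\mu$ always has a finite second moment. Let $H$ be the group and $H^+$ the monoid generated by its support. Let $(\psi_t)_{t\in\mathbb{Z}}$ be independent of law $\mu$, and put
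$$\Phi_{s,t}=\psi_t\cdots\psi_{s+1},\qquad K_t=\max(\|\psi_t\|,\|\psi_t^{-1}\|).$$
Thus $\Phi_n=\Phi_{0,n}$ and $\log K_t\in L^2$. We write $o(\sqrt n)$ for a random quantity, depending on $n$ but not on the words or the times in $[0,n]$ under consideration, whose quotient by $\sqrt n$ tends to $0$ in probability. We write $x\lesssim y$ if $x\le e^{o(\sqrt n)}y$.

\begin{lemma}\label{donsker}
Let $(Y_t)$ be a stationary ergodic integrable sequence whose centered partial sums satisfy Donsker's theorem, possibly with variance zero.
\begin{enumerate}
\item If $m_n/\sqrt n\to0$, then the sums of the $Y_t$ over subintervals of $[0,n]$ of length at most $m_n$ are $o(\sqrt n)$.
\item If $\E Y_1>0$, then $R_s:=\sup_{t\ge s}(-\sum_{s<v\le t}Y_v)$ satisfies $R_s/s\to0$ almost surely, and $\max_{0\le s\le n}R_s=o(\sqrt n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
On intervals of length at most $\epsilon n$, the centered sums divided by $\sqrt n$ are bounded by the modulus of continuity of the rescaled process. On longer intervals, the mean dominates by the ergodic theorem, which also gives $R_s/s\to0$.
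\end{proof}

In particular, the product of the numbers $CK_t$ over an interval of length at most $m_n$ is $\lesssim1$.

\paragraph*{Finite index subgroups.} Let $H_0\subseteq H$ have finite index, and let $\tau_0=0<\tau_1<\cdots$ be the times at which $\Phi_t\in H_0$. The excursions between these times are independent and identically distributed, and $\tau_1$ has an exponential moment. By Wald's identities, $\sum_{t\le\tau_1}\log K_t\in L^2$. So $(\Phi_{\tau_k})_k$ is a random walk with finite second moment, whose steps generate $H_0$. We may thus pass to finite index subgroups of $H$ until Section \ref{s5}, where we return to the original time scale.

\subsection{The tree of invariant free factors}

Let $A=P_1*\dots*P_r*F_m$ be a free group, with $P_i\neq1$, and let $\cF=\{[P_1],\dots,[P_r]\}$. An element or subgroup is \emph{peripheral} if it is conjugate into some $P_i$. A \emph{free splitting} of $(A,\cF)$ is a nontrivial minimal simplicial $A$-tree with trivial edge stabilizers in which the $P_i$ are elliptic. It is a \emph{Grushko tree} if all its vertex stabilizers are peripheral. A \emph{proper free factor} of $(A,\cF)$ is a nonperipheral vertex stabilizer of a free splitting. The pair is \emph{sporadic} if $r+m\le2$ and $(r,m)\ne(0,2)$.

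Among the proper free factor systems of $F$ with finite $H$-orbit, the empty one included, choose a maximal one. Pass to the finite index subgroup of $H$ that fixes each of its conjugacy classes, and repeat inside each of its factors. This produces a finite rooted tree of free factors, called \emph{nodes}, with root $F$. The conjugacy class of each node $A$ is $H$-invariant, the children of $A$ form a free factor system $\cF_A$ of $A$, and by maximality
\begin{equation}\label{irr}
\text{no proper free factor of }(A,\cF_A)\text{ has a finite $H$-orbit of conjugacy classes.}
\end{equation}
We choose the basis of $F$ so that every node is generated by a subset of it. There are then at most $N-1$ nodes of rank at least $2$. Free factors are their own normalizers, so $H$ maps to $\Out(A,\cF_A)$ for every node $A$.

\paragraph*{Relative lengths.} A word $w\in A$ decomposes into \emph{syllables}, which are its maximal subwords contained in a child and its remaining letters. Their number is the \emph{relative length} $|w|_A$. It equals the distance from $*$ to $w*$ in a Grushko tree $T_A$, whose quotient has a central vertex $*$, a loop of length $1$ for each remaining letter, and an edge of length $1/2$ for each child. Let $\|g\|_A$ be the translation length in $T_A$.

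For $a\in\Out(A,\cF_A)$, let $\|a\|_A\geq1$ be the infimal Lipschitz constant of an $a$-equivariant map $T_A\to T_A$. This norm is submultiplicative. Let $\cC_A$ consist of the letters of $A$ and the products of two distinct letters. The distance between the characteristic sets of $x$ and $y$ in a tree is at most half the translation length of $xy$, so Helly's theorem gives
\begin{equation}\label{cand}
C^{-1}\|a\|_A\le\max_{g\in\cC_A}\|a(g)\|_A\le 2\|a\|_A.
\end{equation}
In particular $\|\Phi\|_A\le C\|\Phi\|$ for $\Phi\in H$. Choose a representative $\tilde a$ of each $a$, trivial if $a$ is, such that $|\tilde a(w)|_A\le C\|a\|_A|w|_A$ for all $w$. Put
$$\str_a(w):=|\tilde a(w)|_A/\|a\|_A .$$
By bounded cancellation for Grushko trees \cite{Hor17}, there is a constant $C_0$ with the following property: if a vertex $z$ lies on a geodesic $[x,y]$ of the Cayley tree of $A$, then $\tilde a(z)$ lies within $\frac12C_0\|a\|_A$ of $[\tilde a(x),\tilde a(y)]$ in $T_A$. Let $N_\sigma(w)$ be the maximal number of disjoint copies of $\sigma^{\pm1}$ in $w$. It follows that
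\begin{equation}\label{super}
\str_a(w)\ge N_\sigma(w)\,(\str_a(\sigma)-2C_0).
\end{equation}

Let $\lambda_A=\lim\frac1n\log\|\Phi_n\|_A$, which exists by Kingman's theorem. If $A$ is sporadic, then $H$ preserves a Grushko tree, so $\|\cdot\|_A$ is bounded on $H$ and $\lambda_A=0$. If $\lambda'>\lambda_A$, choose $m$ with $\E\log\|\Phi_m\|_A<\lambda'm$. Cutting time into blocks of length $m$ and applying Lemma \ref{donsker}, we get
\begin{equation}\label{slow}
\|\Phi_{s,t}\|_A\lesssim e^{\lambda'(t-s)}\qquad(0\le s\le t\le n).
\end{equation}

\subsection{Pseudo-orbits}

A \emph{gauge} on $A$ is a function $\rho:A\to\mathbb{R}_+$ which is subadditive, invariant under inversion, and does not increase when passing to a subword. Examples are $|\cdot|$ and $|\cdot|_A$. The gauge of a segment in the Cayley tree is that of its label.

\begin{lemma}\label{five}
If $\gamma,\gamma'\in A$ do not commute, and $\gamma,\gamma',z^{-1}\gamma z,z^{-1}\gamma'z$ all have gauge at most $D$, then $\rho(z)\le5D$.
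\end{lemma}

\begin{proof}
The projection of a vertex $x$ to the axis of $\gamma$ lies on $[x,\gamma x]$, and similarly for $\gamma'$. So after removing from $[1,z]$ an initial and a terminal segment of gauge at most $D$, what remains lies on both axes. The overlap of these axes is shorter than $\|\gamma\|+\|\gamma'\|$. It is therefore covered by three periods of one of them, and each period has gauge at most $D$.
\end{proof}

For $\psi\in H$ and a node $A$, choose $\psi^A\in\mathrm{Aut}(A)$ representing the restriction of $\psi$ and sending letters to words of length at most $C\|\psi\|$. If $P\subseteq A$ is another node, then $\psi^A(y)=\gamma\psi^P(y)\gamma^{-1}$ for all $y\in P$, where $|\gamma|\le C\|\psi\|$. This follows from Lemma \ref{five}, or by taking $\gamma$ shortest if $P$ is cyclic.

\begin{de}
A \emph{pseudo-orbit} in $A$ is a sequence $(w_v)_{s\le v\le t}$ in $A$ such that
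$$w_v=\alpha_v\,\psi_v^A(w_{v-1})\,\beta_v\quad\text{with}\quad|\alpha_v|,|\beta_v|\le CK_v.$$
It is \emph{small} if $[s,t]\subseteq[0,n]$ and $|w_s|\le C\max_{1\le v\le n}K_v$.
\end{de}

Only finitely many values of $C$ will be needed in this definition, and our estimates may depend on them. Bounded cancellation provides two examples besides true orbits. First, suitable cyclically reduced representatives of the classes $\Phi_{s,v}(g)$ form a pseudo-orbit. Second, let a \emph{marked segment} be a triple $\kappa=(\ell,\zeta,\zeta')$, where $\ell$ is a line in the Cayley tree of $A$ and $\zeta,\zeta'\in\partial A$ are not endpoints of $\ell$. For an automorphism $a$, let $a\kappa$ be the word read on $a(\ell)$ between the projections of $a(\zeta)$ and $a(\zeta')$. It only depends on the outer class of $a$. The projections are medians of triples of boundary points, so $(\Phi_{s,v}\kappa)_v$ is a pseudo-orbit.

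Let $P\subseteq A$ be nodes and $w\in A$. For a left coset of $P$, read the word between the projections of $1$ and $w$ to the subtree spanned by this coset. The nontrivial words obtained in this way are the maximal subwords of $w$ in $P$.

\begin{lemma}\label{syl}
Let $(w_v)$ be a pseudo-orbit in $A$, and let $P\subseteq A$ be a node. One can identify the left cosets of $P$ at consecutive times by bijections so that, for each coset, the words $(y_v)$ read in it form a pseudo-orbit in $P$.
\end{lemma}

\begin{proof}
Let $\gamma$ be as above for $\psi_v$, and let $\theta(x)=\alpha_v\psi^A_v(x)\gamma$. Then $\theta(xy)=\theta(x)\psi_v^P(y)$ for $y\in P$, so $\theta$ permutes the cosets. It sends $1$ and $w_{v-1}$ within $CK_v$ of $1$ and $w_v$. Let $z$ be the projection of a vertex $x$ to a coset, and $z'$ the projection of $\theta(x)$ to the image coset. Since $z\in[x,\theta^{-1}(z')]$, the point $\theta(z)$ is within $CK_v$ of $[\theta(x),z']$, and hence of $z'$. So $\theta$ commutes with projections up to $CK_v$.
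\end{proof}

We call these sequences $(y_v)$ the \emph{$P$-tracks} of $(w_v)$.

\begin{lemma}\label{gauge}
Let $A$ have rank at least $2$, let $\rho$ be a gauge, and let $(w_v)_{s\le v\le t}$ be a pseudo-orbit in $A$. Let $a_v\in\mathrm{Aut}(A)$ represent $\Phi_{v,t}$, with $a_t=\mathrm{id}$, and let $D_v$ be the maximum of $\rho(a_v(x))$ over all letters $x$. Then $w_t=\alpha\,a_s(w_s)\,\beta$ with
$$\rho(\alpha),\rho(\beta)\le C\Big(D_s+\sum_{v=s+1}^tK_vD_v\Big).$$
\end{lemma}

\begin{proof}
The automorphisms $a_v\psi_v^A$ and $a_{v-1}$ differ by conjugation by an element $z_v$, and Lemma \ref{five} gives $\rho(z_v)\le CK_vD_v+5D_{v-1}$. Now iterate the identity $a_v(w_v)=a_v(\alpha_v)\,z_v\,a_{v-1}(w_{v-1})\,z_v^{-1}\,a_v(\beta_v)$.
\end{proof}

Given $a_{v'}$ and $v\le v'$, one may take $a_v=a_{v'}\psi_{v'}^A\cdots\psi_{v+1}^A$. Hence
\begin{equation}\label{near}
D_v\lesssim D_{v'}\quad\text{if }0\le v'-v\le m_n,\text{ where }m_n/\sqrt n\to0.
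\end{equation}

\section{Fully irreducible automorphisms of free products}\label{s2}

In this section $A$ is a nonsporadic node, and we write $\cF=\cF_A$ and $\cC=\cC_A$. Every element of $\cC$ is elliptic in some free splitting of $(A,\cF)$.

\subsection{Background}

\paragraph*{The free factor graph.} Let $\mathcal{O}$ be the space of metric Grushko trees and $\overline{\mathcal{O}}$ its closure, which is projectively compact. Let $\FF$ be the free factor graph of $(A,\cF)$, as defined in \cite{GH22}. It is Gromov hyperbolic. We now write $o$ for the image of $T_A$ in $\FF$, so that the tree $T_A\cdot a$, obtained by precomposing the action with $a$, projects to $a^{-1}o$. An element of $\Out(A,\cF)$ is \emph{fully irreducible} if no positive power of it preserves the conjugacy class of a proper free factor. We only use arational trees, which are certain trees with dense orbits in $\overline{\mathcal{O}}$, through the following statement.

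\begin{theo}[Guirardel--Horbez \cite{GH22}]\label{GH}\
\begin{enumerate}
\item A subgroup satisfying \eqref{irr} contains a fully irreducible element. An element is fully irreducible if and only if it is loxodromic on $\FF$.
\item Let $T_k\in\mathcal{O}$ converge to $T\in\overline{\mathcal{O}}$. If $T$ is not arational, the images of the $T_k$ have no accumulation point in $\partial\FF$. If $T$ is arational, they converge to a point of $\partial\FF$ which only depends on $T$. Two arational trees give the same point if and only if they are related by an equivariant alignment-preserving bijection.
\item There is an equivariant measurable assignment of a nonempty finite set of conjugacy classes of proper free factors to each nonarational tree.
\end{enumerate}
\end{theo}

In particular, $\|a\|_A\to\infty$ when $a^{-1}o$ tends to a point of $\partial\FF$, since otherwise the trees $T_A\cdot a$ would accumulate on a tree with integral translation lengths.

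\paragraph*{Laminations.} Let $\phi$ be fully irreducible and let $\xi^\pm=\lim\phi^{\pm k}o$. After taking a power, $\phi^{\pm1}$ are rotationless, and $\phi$ has a relative train track representative whose top stratum is exponentially growing and aperiodic, and whose lower strata realize $\cF$. Let $\Lambda$ be the attracting lamination of the top stratum, and $\Lambda^-$ the dual lamination of $\phi^{-1}$. A \emph{leaf} is a lift of a generic line of $\Lambda$ to the Cayley tree of $A$, and a \emph{leaf word} is a nontrivial finite subword of a leaf. Collapsing the lower strata gives a Grushko tree $T_\phi$. With the Perron--Frobenius metric, the rescaled trees $T_\phi\cdot\phi^k$ converge to a tree $T^+$, and there is an equivariant map $T_\phi\to T^+$ which is isometric on leaves. We use the following standard facts \cite[Section 3]{BFH00}.
\begin{itemize}
\item[(L1)] For every leaf word $\sigma$, all leaf words of sufficiently large relative length contain $\sigma^{\pm1}$.
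\item[(L2)] For every leaf word $\sigma$, there is a Grushko tree, covered by leaves, such that two leaves which share an edge in it also share a segment labelled $\sigma^{\pm1}$ in the Cayley tree.
\item[(L3)] There is no free splitting of $(A,\cF)$ whose vertex groups carry all leaves.
\end{itemize}
For (L2), take $T_\phi\cdot\phi^{-k}$ with $k$ large, and use that the $k$-th iterate of an edge of the top stratum is a leaf segment containing $\sigma^{\pm1}$. For (L3), note that the smallest free factor system carrying $\cF$ and $\Lambda$ is $\phi$-invariant.

\begin{theo}[Handel--Mosher {\cite[Theorem H and Part III]{HM20}}]\label{WA}
Every line is attracted to $\Lambda$ by $\phi$, or attracted to $\Lambda^-$ by $\phi^{-1}$, or carried by the nonattracting subgroup system of $\Lambda$. This system is either $\cF$, or $\cF\cup\{[\langle c\rangle]\}$ for a nonperipheral element $c$ whose conjugacy class is fixed by $\phi$.
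\end{theo}

Such a $c$ is elliptic in no free splitting, because the smallest free factor of $(A,\cF)$ containing it is $\phi$-invariant.

\subsection{Stretching and recurrence}

Neighborhoods below are taken in $\FF\cup\partial\FF$.

\begin{lemma}\label{stretch}
There are a leaf word $\sigma_0$ and a neighborhood $U^-$ of $\xi^-$ such that $\str_a(\sigma_0)\ge2C_0+2$ whenever $a^{-1}o\in U^-$. Consequently, $\str_a(\sigma)\ge C^{-1}|\sigma|_A-2$ for all such $a$ and all leaf words $\sigma$.
\end{lemma}

\begin{proof}
Otherwise, by \eqref{super}, there are $a_k$ with $a_k^{-1}o\to\xi^-$ such that $\limsup_k\str_{a_k}(\sigma)\le4C_0+2$ for every leaf word $\sigma$. By \eqref{cand}, a subsequence of the based trees $(T_A\cdot a_k)/\|a_k\|_A$ converges to a nontrivial action. Its minimal subtree $T\in\overline{\mathcal{O}}$ contains a point which is moved a bounded distance by all leaf words. By Theorem \ref{GH}, there is an equivariant alignment-preserving bijection $T^+\to T$. The composition $T_\phi\to T^+\to T$ is monotone on leaves, and the images of edges have lengths bounded below. So a leaf word of relative length $l$ moves any given point of $T$ by at least $C^{-1}l-C$, a contradiction. The last assertion follows from (L1) and \eqref{super}.
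\end{proof}

For $\xi\in\partial\FF$, let $Z(\xi)$ be the set of lines each of whose finite subwords appears in the axis of some $b(g)^{\pm1}$, with $g\in\cC$, $b\in\Out(A,\cF)$ and $bo$ arbitrarily close to $\xi$. This set is closed, and $hZ(\xi)=Z(h\xi)$. If $\xi_k\to\xi$, then a line contained in all $Z(\xi_k)$ is in $Z(\xi)$.

\begin{lemma}\label{rec}\
\begin{enumerate}
\item The set $Z(\xi^+)$ contains the leaves of $\Lambda$ and no generic line of $\Lambda^-$. Each of its lines which is not carried by $\cF$ contains all leaf words, up to inversion.
\item For every leaf word $\sigma$, there are an integer $L$ and a neighborhood $U^+(\sigma)$ of $\xi^+$ such that, if $bo\in U^+(\sigma)$ and $g\in\cC$, then every subword of relative length at least $L$ of the axis of $b(g)$ contains $\sigma^{\pm1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $Z=Z(\xi^+)$, which is $\phi$-invariant. Let $\sigma_0^-$ be the word given by Lemma \ref{stretch} for $\phi^{-1}$. Suppose that $bo$ is close to $\xi^+$ and that the axis of $b(g)$ contains $\sigma_0^-$. Applying \eqref{super} to $b^{-1}$ and to high powers of a period of this axis gives $\|g\|_A\ge2\|b^{-1}\|_A/|\sigma_0^-|$. This is impossible if $bo$ is close enough to $\xi^+$. So no line of $Z$ contains $\sigma_0^-$, and therefore none is attracted to $\Lambda^-$ by $\phi^{-1}$.

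Next, the axis of the element $c$ of Theorem \ref{WA} is not in $Z$. Indeed, for each child $P_i$, choose $p_i\in P_i$ lying in no proper free factor of $P_i$. The family $\{c,p_1,\dots,p_r\}$ is elliptic in no free splitting of $A$. By Whitehead's lemma \cite{Sta99}, there is a basis in which its Whitehead graph is connected and has no cut vertex. If the axis of $b(g)$ contained a long enough segment of the axis of $c$, then the Whitehead graph of $\{b(g),p_1,\dots,p_r\}$ would contain this graph. This contradicts Whitehead's lemma, since the latter family is elliptic in a free splitting.

So every line in the set $Z'$ of lines of $Z$ not carried by $\cF$ is attracted to $\Lambda$. Let $V$ be an open neighborhood of a leaf such that $\phi(V)\subseteq V$ and all lines in $V$ contain $\sigma^{\pm1}$. The lines of $Z'$, pointed at a junction between two syllables, form a compact set. Hence $\phi^k(Z')\subseteq V$ for some $k$. Since $Z'$ is $\phi$-invariant, all its lines contain $\sigma^{\pm1}$.

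If (2) failed, we could center longer and longer offending subwords at a junction near their middle syllable, and obtain in the limit a line of $Z'$ avoiding $\sigma^{\pm1}$. Finally, (2) applied to $b=\phi^k$ and a nonperipheral $g\in\cC$ shows that leaves belong to $Z$.
\end{proof}

With $L$ as in Lemma \ref{rec}, call a word \emph{$\sigma$-rich} if all its subwords of relative length at least $L$ contain $\sigma^{\pm1}$. Let $\rho_\sigma(w)$ be the least number of $\sigma$-rich words whose concatenation is $w$. This is a gauge, and
\begin{equation}\label{count}
N_\sigma(w)\ge|w|_A/L-\rho_\sigma(w).
\end{equation}

\begin{cor}\label{rich}\
\begin{enumerate}
\item If $bo\in U^+(\sigma)$, then $b$ has a representative sending every letter to a word of $\rho_\sigma$-gauge at most $5$.
\item If $a^{-1}o\in U^-$ and $bo\in U^+(\sigma_0)$, then $\|ab\|_A\ge C^{-1}\|a\|_A\|b\|_A$.
\end{enumerate}
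\end{cor}

\begin{proof}
(1) Choose a representative such that $1$ lies on the axis of $b(x_1)$, where $x_1$ is the first letter. For another letter $x$, the path from $1$ to the axis of $b(x)$ follows the axis of $b(x_1)$, and then possibly the bridge between the two axes, which lies on the axis of $b(x_1x)$. So $[1,b(x)]$ is covered by five segments of translates of axes of elements of $b(\cC)$.

(2) By \eqref{cand}, choose $g\in\cC$ with $\|b(g)\|_A\ge C^{-1}\|b\|_A$. Applying \eqref{count} and \eqref{super} to high powers of a period of the axis of $b(g)$, we get $\|ab(g)\|_A\ge2\|a\|_A\|b(g)\|_A/L$.
\end{proof}

\subsection{Covering by leaf segments}

\begin{lemma}\label{cover}
There are a constant $C$ and a finite set $\mathcal{K}$ of marked segments of leaves with the following property. If $a^{-1}o\in U^-$, then $a$ has a representative sending every letter to a concatenation of at most $C$ words, each of which either lies in a child of $A$ or is a subword of $(a\kappa)^{\pm1}$ for some $\kappa\in\mathcal{K}$.
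\end{lemma}

\begin{proof}
Throughout, $a$ ranges over the automorphisms whose outer class satisfies $a^{-1}o\in U^-$. Given a leaf $\ell$, choose $\zeta\in\partial A$ which is not an endpoint of $\ell$, and let $z_\ell(a)$ be the projection of $a(\zeta)$ to $a(\ell)$. Say that two leaves $\ell,\ell'$ are \emph{close} if there are $C$ and $\mathcal{K}$, independent of $a$, such that $[z_\ell(a),z_{\ell'}(a)]$ is always a concatenation of at most $C$ words as in the statement. This does not depend on the choices of $\zeta$, and it is an $A$-invariant equivalence relation. It suffices to prove that all leaves are close. Indeed, $\ell$ is then close to $x\ell$ for each letter $x$, and we conjugate $a$ so that $z_\ell(a)=1$.

Suppose that two distinct leaves $\ell,\ell'$ share a segment labelled $\sigma_0$. In $T_A$, the images of its endpoints under $\tilde a$ are at distance at least $(2C_0+2)\|a\|_A$, and they lie within $\frac12C_0\|a\|_A$ of both image lines. So these lines overlap in $T_A$ along a segment of length at least $2$, and they meet in the Cayley tree. Choose for $\zeta$ an endpoint of $\ell'$, and for $\zeta'$ an endpoint of $\ell$. Then $z_\ell(a)$ and $z_{\ell'}(a)$ both lie in $a(\ell)\cap a(\ell')$. If the leaves have a common endpoint, these two points are equal. Otherwise, the intersection is the image of a fixed marked segment. So $\ell$ and $\ell'$ are close.

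Let $T$ be given by (L2) for $\sigma_0$. Consider the equivalence relation on leaves generated by sharing an edge of $T$. Equivalent leaves are close. The union of an equivalence class is a subtree $Y$, and these subtrees cover $T$ without sharing edges. Let $v$ be a vertex lying in two of them, $Y$ and $Y'$.

We claim that $\mathrm{Stab}(v)\cap\mathrm{Stab}(Y)\ne1$. If not, then for every $\gamma\in A$, detach $\gamma Y$ from $\gamma v$ and reconnect it by a new edge. The new edges have trivial stabilizers, they have old edges on both sides, and no leaf crosses them. Collapsing the old edges yields a free splitting that contradicts (L3).

So let $q\ne1$ fix $v$ and preserve $Y$, and let $\ell$ be a leaf in $Y$. Then $\ell$ is close to $q\ell$. The segment $[z_\ell(a),a(q)z_\ell(a)]$ meets the axis of $a(q)$. This axis lies in the subtree preserved by $a(\mathrm{Stab}(v))$, which is spanned by a coset of a child. The same argument applies to a leaf $\ell'$ in $Y'$, with the same coset. Hence $\ell$ and $\ell'$ are close. Since $T$ is connected, all leaves are close.
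\end{proof}

\section{The random walk on one free product}\label{s3}

Let $A$ be a nonsporadic node. Since $H$ contains a loxodromic element, at most two points of $\partial\FF$ have a finite $H$-orbit. Passing to a finite index subgroup, we assume from now on that these points are fixed, for every nonsporadic node.

\subsection{A dichotomy}

We will use the following form of the maximum principle: a stationary probability measure on a countable $H$-set is concentrated on finite orbits. Indeed, the set of its atoms of maximal mass is finite and invariant, and one can remove it and repeat.

\begin{prop}\label{dich}
Either \emph{(a)} $H^+$ contains two loxodromic elements of $\FF$ with disjoint fixed point sets, or \emph{(b)} there is a fully irreducible $\phi\in H$ such that $H$ fixes $\xi^+$, $\xi^-$, $\Lambda$ and $\Lambda^-$.
\end{prop}

\begin{proof}
The orbit $H^+o$ is unbounded. Otherwise, by Theorem \ref{GH}(2), a Ces\`aro limit of the laws of the projective trees $T_A\cdot\Phi_n$ would be a stationary measure concentrated on nonarational trees. Theorem \ref{GH}(3) and the maximum principle would then contradict \eqref{irr}.

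By the classification of semigroups of isometries of hyperbolic spaces \cite[Section 6.2]{DSU17}, either (a) holds, or $H$ preserves a set of one or two boundary points. In the latter case, we can choose a fully irreducible $\phi\in H$ such that $H$ fixes $\xi^+$. For $h\in H$, the images of the leaves under $h$ lie in $Z(\xi^+)$ and are not carried by $\cF$. So $\Lambda\subseteq h\Lambda$ by Lemma \ref{rec}, and $H$ preserves $\Lambda$. Dual laminations have the same stabilizer \cite[Corollary 1.3]{HM19}, so $H$ preserves $\Lambda^-$.

The generic lines of $\Lambda^-$ lie in $Z(\xi^-)$, hence in $Z(\phi^kh\xi^-)$ for all $h\in H$ and all $k$. If $h\xi^-\ne\xi^-$, then $\phi^kh\xi^-\to\xi^+$, and these lines lie in $Z(\xi^+)$. This contradicts Lemma \ref{rec}.
\end{proof}

\subsection{Good times and additivity}

Given neighborhoods $V^\pm$ of $\xi^\pm$, a time $t$ is \emph{forward $m$-good} if $\Phi_{t,u}^{-1}o\in V^-$ for all $u\ge t+m$. It is \emph{backward $m$-good} if $\Phi_{s,t}o\in V^+$ for all $s\le t-m$, and \emph{$m$-good} if both conditions hold. We write $X(s,t)=\log\|\Phi_{s,t}\|_A$.

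\begin{prop}\label{onenode}
Assume that $\lambda_A>0$. One can choose a fully irreducible $\phi\in H$ so that the following holds.
\begin{enumerate}
\item For all neighborhoods $V^\pm$, there is $m$ such that $0$ is $m$-good with positive probability. There is also a sequence $m_n$ with $m_n/\sqrt n\to0$ such that, with probability tending to $1$, every subinterval of $[0,n]$ of length $m_n$ contains an $m_n$-good time.
\item There is a process $S_A$ whose increments are of the form $\lambda_A+M_t+\eta_{t-1}-\eta_t$, where $M_t$ and $\eta_t$ are stationary $L^2$ functions of $(\psi_v)_{v\le t}$ and $(M_t)$ is a sequence of martingale differences, such that
$$|X(s,t)-(S_A(t)-S_A(s))|\le E_s\qquad(t\ge s),$$
where $E_s/s\to0$ almost surely and $\max_{0\le s\le n}E_s=o(\sqrt n)$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Case (a).} Choose a loxodromic $\phi\in H^+$. The sequences $\Phi_{0,k}^{-1}o$ and $\Phi_{-k,0}o$ are independent nonelementary right random walks on $\FF$. By Gou\"ezel's theorem \cite[Theorem 1.3]{Gou22}, such a walk $x_k$ converges almost surely to a boundary point $x_\infty$, and $\mathbb{P}[(x_k|x_\infty)_o\le\epsilon k]\le e^{-\epsilon k}$ for some $\epsilon>0$ and all $k$. The two limit laws are stationary, and they are not Dirac masses. Since $\phi\in H^+$, their supports contain $\xi^-$ and $\xi^+$ respectively. This proves the first assertion of (1).

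Choose smaller neighborhoods $V_1^\pm$ of $\xi^\pm$ such that any point having a large enough Gromov product with a point of $V_1^\pm$ lies in $V^\pm$. For large $k$, the event $\{\Phi_{t,t+k}^{-1}o\in V_1^-,\ \Phi_{t-k,t}o\in V_1^+\}$ has probability bounded below. Outside a set of probability exponentially small in $k$, it implies that $t$ is $k$-good. It only depends on $2k$ increments. So, for some $\epsilon>0$,
\begin{equation}\label{gaps}
\mathbb{P}[\text{a given interval of length }2k^2\text{ contains no $k$-good time}]\le Ce^{-\epsilon k}.
\end{equation}
Taking $k=\lceil n^{1/5}\rceil$ finishes the proof of (1).

For (2), let
$$E_v=\sup_{s\le v\le u}\big(X(s,v)+X(v,u)-X(s,u)\big)\geq0.$$
We claim that $E_0\in L^2$. Use good times for $U^-$ and $U^+(\sigma_0)$, and put $J=2k^2+2k$ and $Y_v=\log(CK_v)$. Suppose that $t\in[k,J-k]$ is $k$-good, and let $s\le0\le u$. If $u\ge J$, then Corollary \ref{rich}(2) gives $X(s,u)\ge X(s,t)+X(t,u)-C$. In this case, and trivially if $u<J$, submultiplicativity gives
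$$X(s,0)+X(0,u)-X(s,u)\le C+2(Y_1+\dots+Y_J).$$
The symmetric bound holds on the negative side, and the two sums are independent. By \eqref{gaps} and Markov's inequality,
$$\mathbb{P}[E_0>C+2r]\le Ce^{-\epsilon k}+(CJ^2/r^2)^2 .$$
For $k=\lceil r^{1/10}\rceil$, this is $O(r^{-3})$, which proves the claim. By stationarity, $E_s/\sqrt s\to0$ almost surely.

Let $f_1$ be a weak $L^2$ limit point of the Ces\`aro averages in $k$ of $X(-k,1)-X(-k,0)$, which are bounded in absolute value by $Y_1$. Let $f_t$ be its shifts and $S_A(t)=f_1+\dots+f_t$. Then $S_A(t)$ is a weak limit of averages of $X(-k,t)-X(-k,0)$, so
$$X(0,t)-E_0\le S_A(t)\le X(0,t).$$
In particular $\E f_1=\lambda_A$. Since $X(0,t)$ is independent of the past, the variables $\E[S_A(t)-\lambda_At\mid(\psi_v)_{v\le0}]$ are bounded in $L^2$. Following Gordin \cite{Gor69}, let $\eta_0$ be a weak limit point of their Ces\`aro averages, and let $\eta_t$ be its shifts. Then $M_t=f_t-\lambda_A+\eta_t-\eta_{t-1}$ is a martingale difference.

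\emph{Case (b).} By \cite[Section 3.3]{BFH00}, there is a homomorphism $\chi:H\to\mathbb{R}$, with $\chi(\phi)>0$, such that $a\in H$ multiplies the length in $T_\phi$ of long leaf segments asymptotically by $e^{\chi(a)}$. Lemma \ref{stretch} then shows that
\begin{equation}\label{chi}
\big|\log\|a\|_A-\chi(a)\big|\le C\qquad\text{if }a\in H\text{ and }a^{-1}o\in U^-.
\end{equation}
Since $H$ fixes $\xi^\pm$, there is a symmetric set $Q\subseteq H$ with $Qo$ bounded such that every $a\in H$ can be written $h\phi^k$ with $h\in Q$. Moreover, $a^{\pm1}o$ is then at bounded distance from $\phi^{\pm k}o$. Apply \eqref{chi} to $h^{\pm1}\phi^{k_0}$, for a large fixed $k_0$. As $\log\|\cdot\|_A\geq0$, we find that $\chi$ is bounded on $Q$, and then that $\|\cdot\|_A$ is bounded on $Q$. Hence $\chi(a)=k\chi(\phi)+O(1)$, and for all $a\in H$,
$$\big|\log\|a\|_A-\chi(a)\big|\le C+C\max(0,-\chi(a)).$$
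It follows that $\chi(\psi_1)\in L^2$, and that its mean is nonzero because $\lambda_A>0$. Replacing $\phi$ by $\phi^{-1}$ if necessary, we may assume that the mean is positive, and it then equals $\lambda_A$. Put $S_A(t)=\chi(\Phi_t)$. Assertion (2) follows from Lemma \ref{donsker}. Finally, $a^{\pm1}o\in V^\pm$ as soon as $\chi(a)$ is large enough. So (1) follows from the law of large numbers and from Lemma \ref{donsker}, applied to $\chi(\psi_t)-\lambda_A/2$ in both directions of time.
\end{proof}

By the invariance principle for stationary ergodic martingale differences \cite{Bil99}, the processes $S_A(t)-\lambda_At$ jointly satisfy Donsker's theorem.

\section{The last passage formula}\label{s4}

\subsection{The poset of laminations}

Assume that the drift $\lambda=\lim\frac1n\log\|\Phi_n\|$ is positive. Every node satisfies $\lambda_A\le\lambda$. Call a node \emph{critical} if equality holds, and let $\cP$ be the set of critical nodes. For $p\in\cP$, fix an automorphism as in Proposition \ref{onenode}. We index the objects of Sections \ref{s2} and \ref{s3} by $p$.

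Let $\cL_p$ be the set of finite subwords of the lines $h(\ell)$, in either orientation, where $h\in H^+$ and $\ell$ is a leaf of $\Lambda_p$. Define
$$q\preceq p\quad\Longleftrightarrow\quad\text{all leaf words of }\Lambda_q\text{ belong to }\cL_p .$$
By bounded cancellation, this is equivalent to $\cL_q\subseteq\cL_p$, so the relation is transitive. It implies $q\subseteq p$, because $q$ is the smallest node containing the leaf words of $\Lambda_q$. So it is a partial order. For nonempty $I\subseteq\cP$, write $W_I(s,t)$ for the last passage time of $(S_p)_{p\in I}$.

\begin{theo}\label{formula}
The set $\cP$ is nonempty, and
\begin{align*}
\log\|\Phi_{s,t}\|&\le W_\cP(s,t)+o(\sqrt n)\qquad(0\le s\le t\le n),\\
\log\|\Phi_n\|&\ge W_\cP(0,n)-o(\sqrt n).
\end{align*}
\end{theo}

We begin with two observations. Choose $\lambda'\in(0,\lambda)$ larger than the exponents of all noncritical nodes, and put $W_\emptyset(s,t)=\lambda'(t-s)$. By Lemma \ref{donsker}, $S_p(t)-S_p(s)\ge\lambda'(t-s)-o(\sqrt n)$. So, up to errors $o(\sqrt n)$, the quantity $W_I$ is nondecreasing in $I$, and for $s\le v\le t$ we have
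\begin{align}
\lambda'(v-s)+W_I(v,t)&\le W_I(s,t),\label{W1}\\
S_q(v)-S_q(s)+W_{\{r\prec q\}}(v,t)&\le W_{\{r\preceq q\}}(s,t).\label{W2}
\end{align}

Next, let $\sigma$ be a leaf word of $\Lambda_q$, and let $(w_v)_{s\le v\le t}$ be a pseudo-orbit in $q$, with $[s,t]\subseteq[0,n]$. Assume that $t$ is backward $m_n$-good for $U_q^+(\sigma)$, where $m_n/\sqrt n\to0$. In Lemma \ref{gauge} for the gauge $\rho_\sigma$, we can take $D_v\le5$ for $v\le t-m_n$ by Corollary \ref{rich}(1), and $D_v\lesssim1$ for the remaining times by \eqref{near}. Therefore
\begin{equation}\label{few}
\rho_\sigma(w_t)\lesssim1+|w_s|.
\end{equation}

\subsection{The upper bound}

Add a greatest element $\infty$ to $\cP$, and let $\cL_\infty$ be the set of all words. For $p\in\cP\cup\{\infty\}$ and a node $A$, let $I(p,A)$ be the set of $q\in\cP$ such that $q\preceq p$ and $q\subseteq A$.

\begin{prop}\label{upper}
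Every small pseudo-orbit $(w_v)_{s\le v\le t}$ in $A$ whose terms all lie in $\cL_p$ satisfies $|w_t|\lesssim\exp W_{I(p,A)}(s,t)$.
\end{prop}

Taking $p=\infty$ and $A=F$, and following the orbits of the letters, we obtain the first inequality of Theorem \ref{formula}. We also obtain $\cP\ne\emptyset$, since otherwise the drift would be at most $\lambda'$.

\begin{proof}
We argue by induction on $A$, starting from the nodes without children, for all $p$ at once. Only finitely many leaf words and neighborhoods will be used, so we can fix one sequence $m_n$ in Proposition \ref{onenode}(1) for all of them. Let $I'=I(p,A)\smallsetminus\{A\}$.

Consider a track of $(w_v)$ in a child of $A$, and let $v$ be the first time at which it is nontrivial. From then on it is a small pseudo-orbit with terms in $\cL_p$. By induction,
\begin{equation}\label{child}
\text{its length at time $t$ is }\lesssim\exp W_{I'}(v,t).
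\end{equation}
At most $|w_v|_A$ tracks are nontrivial at time $v$. Hence
\begin{equation}\label{sum}
|w_t|\lesssim\sum_{v=s}^t(1+|w_v|_A)\exp W_{I'}(v,t).
\end{equation}

\emph{Case 1: $A$ is not critical.} Lemma \ref{gauge} for the gauge $|\cdot|_A$, together with \eqref{slow}, gives $|w_v|_A\lesssim e^{\lambda'(v-s)}$. If $A$ is cyclic, this bound is immediate. We conclude by \eqref{sum} and \eqref{W1}.

\emph{Case 2: $A=q$ is critical and $q\not\preceq p$.} Choose a leaf word $\sigma$ of $\Lambda_q$ which is not in $\cL_p$. No $w_v$ contains $\sigma^{\pm1}$. By \eqref{count} and \eqref{few}, we get $|w_v|_A\lesssim1$ at all good times for $U^+_q(\sigma)$. Every time in $[s,t]$ comes at most $m_n$ steps after $s$ or after a good time, and one step multiplies $1+|w_v|_A$ by at most $CK_{v+1}$. So $|w_v|_A\lesssim1$ for all $v$, and we conclude as in Case 1.

\emph{Case 3: $A=q=p$.} By Proposition \ref{onenode}(2), we have $\|\Phi_{u,v}\|_A\lesssim\exp(S_q(v)-S_q(s))$ for $s\le u\le v$. So Lemma \ref{gauge} gives $|w_v|_A\lesssim\exp(S_q(v)-S_q(s))$. We conclude by \eqref{sum} and \eqref{W2}.

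\emph{Case 4: $A=q\prec p$.} Here \eqref{sum} is too crude, because words of $\cL_p$ could a priori feed nodes that are not below $q$. We use Lemma \ref{cover} instead. For $\kappa\in\mathcal{K}$ and $v\in[s,t]$, the sequence $(\Phi_{v,u}\kappa)_{u\ge v}$ is a small pseudo-orbit with terms in $\cL_q$. By Case 3 and \eqref{W1}, all words $\Phi_{v,t}\kappa$ have length at most some $R\geq1$ with
$$R\lesssim\exp W_{\{r\preceq q\}}(s,t).$$
Let $\rho(w)$ be the least number of pieces in a decomposition of $w$ into subwords that either lie in a child or have length at most $R$. This is a gauge. In Lemma \ref{gauge}, we can take $D_v\le C$ whenever $v\le t-m_n$ is good for $U_q^-$, by Lemma \ref{cover}. So $D_v\lesssim1$ for all $v$, by \eqref{near}, and therefore $\rho(w_t)\lesssim1$. By \eqref{child} and \eqref{W1}, each piece lying in a child has length $\lesssim\exp W_{I'}(s,t)$. Thus
$$|w_t|\lesssim\exp W_{\{r\preceq q\}}(s,t)+\exp W_{I'}(s,t).$$
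Both index sets are contained in $I(p,A)$, which finishes the proof.
\end{proof}

\subsection{The lower bound}

Fix a chain $p_1\succ\dots\succ p_k$ and numbers $0=\theta_0<\dots<\theta_k=1$. Put $t_j=\lfloor n\theta_j\rfloor$ and $\Delta_j=S_{p_j}(t_j)-S_{p_j}(t_{j-1})$. We will prove that
\begin{equation}\label{low}
\log\|\Phi_n\|\ge\Delta_1+\dots+\Delta_k-o(\sqrt n).
\end{equation}
This implies the second inequality of Theorem \ref{formula}. Indeed, by Donsker's theorem, restricting the times in $W_\cP(0,n)$ to a fine enough fixed grid changes it by at most $\epsilon\sqrt n$ with probability at least $1-\epsilon$. In this subsection, $(w_v)$ denotes a pseudo-orbit of cyclically reduced representatives of the images of a conjugacy class of $F$.

\paragraph*{Survival.} Let $p\in\cP$. Proposition \ref{onenode}(2) gives
$$\|\Phi_{v,u}\|_p/\|\Phi_{0,u}\|_p\le\exp(E_0+E_v-S_p(v))\qquad(0\le v\le u),$$
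and the right side decays exponentially in $v$, almost surely. Also $\frac1v\log K_v\to0$. So for $M$ large, the following event $\Omega_p(t)$ has positive probability: the time $t$ is forward $M$-good for $U_p^-$, and
$$\sum_{v=t+1}^uK_v\|\Phi_{v,u}\|_p\le M\|\Phi_{t,u}\|_p\qquad\text{for all }u\ge t.$$
This event only depends on the increments after time $t$. Suppose that it holds. Let $(y_v)$ be a $p$-track of $(w_v)_{v\ge t}$, let $u\ge t+M$, and put $a=\Phi_{t,u}$. Lemma \ref{gauge} and \eqref{super} give, for every leaf word $\sigma$,
$$|y_u|_p\ge\|a\|_p\big(N_\sigma(y_t)(\str_a(\sigma)-2C_0)-CM\big).$$
By Lemma \ref{stretch}, we can therefore fix a leaf word $\sigma_p$ of $\Lambda_p$ so long that, on $\Omega_p(t)$,
\begin{equation}\label{surv}
|y_u|_p\ge N_{\sigma_p}(y_t)\,\|\Phi_{t,u}\|_p\qquad(u\ge t+M).
\end{equation}
Note that $N_{\sigma_p}(w_t)$ is the sum of the numbers $N_{\sigma_p}(y_t)$ over all $p$-tracks.

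\paragraph*{Births.} Let $1\le j<k$. Since $\sigma_{p_{j+1}}\in\cL_{p_j}$, there are $h_1,\dots,h_{r_j}$ in the support of $\mu$ such that the image of a leaf of $\Lambda_{p_j}$ under $h_{r_j}\cdots h_1$ contains $\sigma_{p_{j+1}}$. Take a leaf word $\sigma'_j$ of $\Lambda_{p_j}$ whose image contains this copy far from both of its ends. By bounded cancellation, if $\psi_{t+i}=h_i$ for $1\le i\le r_j$, then
\begin{equation}\label{birth}
N_{\sigma_{p_{j+1}}}(w_{t+r_j})\ge N_{\sigma'_j}(w_t).
\end{equation}
Let $G_j(t)$ be the intersection of three events: the time $t$ is backward $M'$-good for $U^+_{p_j}(\sigma'_j)$; we have $\psi_{t+i}=h_i$ for $1\le i\le r_j$; and $\Omega_{p_{j+1}}(t+r_j)$ holds. These events are independent, so $G_j(t)$ has positive probability if $M'$ is large.

\begin{proof}[Proof of \eqref{low}]
Let $v_0$ be the first time $t\ge0$ at which $\Omega_{p_1}(t)$ holds. For $1\le j<k$, let $u_j$ be the first time $t\ge t_j$ at which $G_j(t)$ holds, and put $v_j=u_j+r_j$. By stationarity and ergodicity, the laws of $v_0$ and of $u_j-t_j$ are those of finite random variables and do not depend on $n$. Start $(w_v)$ at time $v_0$ from a fixed cyclically reduced word containing $\sigma_{p_1}$. Put $N_j=N_{\sigma_{p_{j+1}}}(w_{v_j})$. We show by induction that
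$$\log N_j\ge\Delta_1+\dots+\Delta_j-o(\sqrt n)\qquad(0\le j<k).$$
This is clear for $j=0$. For $j\geq1$, consider the $p_j$-tracks that contain $\sigma_{p_j}^{\pm1}$ at time $v_{j-1}$. Apply \eqref{surv}, \eqref{few} and \eqref{count} to each of them at time $u_j$, and sum. Together with \eqref{birth}, this gives, with probability tending to $1$,
$$N_j\ge N_{\sigma'_j}(w_{u_j})\ge\frac1LN_{j-1}\|\Phi_{v_{j-1},u_j}\|_{p_j}-e^{o(\sqrt n)}|w_{v_{j-1}}|.$$
By induction and Proposition \ref{onenode}(2), the first term is at least $\exp(\Delta_1+\dots+\Delta_j-o(\sqrt n))$, which is $\exp(\lambda t_j+o(n))$. The second term is at most $\exp(\lambda t_{j-1}+o(n))$, by the definition of $\lambda$, so it is negligible. This completes the induction.

A last application of \eqref{surv} gives $|w_n|\ge N_{k-1}\|\Phi_{v_{k-1},n}\|_{p_k}$. Since $|w_n|=\|\Phi_{v_0,n}(w_{v_0})\|\lesssim\|\Phi_n\|$, we obtain \eqref{low}.
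\end{proof}

\section{Central limit theorem}\label{s5}

\subsection{From the norm to conjugacy classes}

We keep the assumptions of Section \ref{s4}, and write $W=W_\cP$.

\begin{prop}\label{class}
Let $g\ne1$ be contained in no malnormal subgroup of rank less than $N$ whose conjugacy class has a finite $H$-orbit. Let $y_t$ be either $\log\|\Phi_t(g)\|$ or $\log\|\Phi_t\|$. Then $\max_{t\le n}|y_t-W(0,t)|=o(\sqrt n)$.
\end{prop}

\begin{proof}
Fix $0<\alpha<\beta$. We first show that there are deterministic times $m=m(n)\in[\alpha n,\beta n]$ such that
\begin{equation}\label{dense}
\mathbb{P}\big[\|\Phi_m(g)\|\le\|\Phi_m\|/n\big]\to0.
\end{equation}
For a tree $T$ in the closure of unprojectivized outer space, let $\mathcal{N}(T)=\sup_h\|h\|_T/\|h\|$. This is a maximum over finitely many elements, so it is continuous. Average over $m\in[\alpha n,\beta n]$ the laws of the projective trees with length functions $h\mapsto\|\Phi_m(h)\|$, and let $\nu$ be any limit point of these averages. It suffices to prove that $g$ is hyperbolic in $\nu$-almost every tree.

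The measure $\nu$ is stationary for the right action. By telescoping, the cocycle $\log(\mathcal{N}(T\cdot\psi)/\mathcal{N}(T))$ has mean $\lambda$ for $\nu\otimes\mu$. Since $\mathcal{N}(T\cdot\Phi)\le\mathcal{N}(T)\|\Phi\|$, its ergodic averages have limit at most $\lambda$, and hence equal to $\lambda$ almost surely. If $T$ does not have dense orbits, let $e(T)\in(0,\infty)$ be the maximal length of an arc with no branch point in its interior. The function $e$ is homogeneous and $\Out(F)$-invariant. So on the invariant set of such trees, the cocycle is the coboundary of $\log(\mathcal{N}/e)$, and its ergodic averages tend to $0$ in probability. As $\lambda>0$, almost every tree has dense orbits.

Such a tree has trivial arc stabilizers \cite{LL03}. Its nontrivial point stabilizers are therefore malnormal, have rank less than $N$, and fall into finitely many conjugacy classes \cite{GL95}. Choosing one of these classes uniformly at random, when there is one, gives a finite stationary measure on a countable set. By the maximum principle, all these classes almost surely have finite $H$-orbits. So $g$ lies in none of the stabilizers, which proves \eqref{dense}.

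By Theorem \ref{formula}, in both cases we have $y_t\le W(0,t)+o(\sqrt n)$ for all $t\le n$, and $y_m\ge W(0,m)-o(\sqrt n)$ at the times given by \eqref{dense}. Fix $\epsilon>0$, and choose one such time in each of the intervals $[i\epsilon n,(i+1)\epsilon n]$ with $1\le i\le\lceil1/\epsilon\rceil$. For $t\le n$, let $m\in[t,t+2\epsilon n]$ be one of them. Then
$$y_t\ge y_m-\log\|\Phi_{t,m}\|\ge W(0,m)-W(t,m)-o(\sqrt n).$$
The difference between $W(0,m)-W(t,m)$ and $W(0,t)$ is at most a constant times the largest oscillation of the processes $S_p(v)-\lambda v$ on intervals of length $2\epsilon n$. We conclude by Donsker's theorem, letting $\epsilon\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Among the finitely generated malnormal subgroups of $F_N$ which contain $g$ and whose conjugacy class has a finite $H$-orbit, choose one of minimal rank, and call it $G$. For the statement about the displacement, take $G=F_N$. The stabilizer of $[G]$ in $H$ maps to $\Out(G)$, because $G$ is its own normalizer. Cyclically reduced lengths in $G$ and in $F_N$ are comparable. In particular, restriction to $G$ preserves the second moment condition.

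Let $H_0$ be a finite index subgroup of this stabilizer whose image in $\Out(G)$ satisfies the standing assumptions of Sections \ref{s1} and \ref{s3}. Let $\tau_k$ be the return times to $H_0$, and let $\lambda_0$ be the drift of the walk $(\Phi_{\tau_k})_k$ on $\Out(G)$. Since $\lambda(g)>0$, we have $\lambda_0>0$. A malnormal subgroup of $G$ is malnormal in $F_N$, so Proposition \ref{class} applies in $G$, by minimality of the rank. It provides a poset $P$ with at most $N-1$ elements and processes $S_p$, of mean increment $\lambda_0$, such that
$$\log\|\Phi_{\tau_k}(g)\|=W_P(S;0,k)+o(\sqrt n)\qquad(k\le n).$$
In particular $\lambda(g)=\lambda_0/\E\tau_1$.

Put $\overline S_p(k)=S_p(k)-\lambda(g)\tau_k$, and let $k(t)$ be defined by $\tau_{k(t)}\le t<\tau_{k(t)+1}$. The length of an excursion and the sum of the $\log K_v$ over it are square integrable, so their maxima over the first $n+1$ excursions are $o(\sqrt n)$. Subtracting the same function from all the $S_p$ subtracts its increment from the last passage time. Therefore
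$$\log\|\Phi_t(g)\|-\lambda(g)t=W_P(\overline S;0,k(t))+o(\sqrt n)\qquad(t\le n).$$
Up to an $L^2$ coboundary, $\overline S$ is a vector-valued martingale with stationary ergodic $L^2$ increments, for the filtration generated by the excursions. So $\overline S(\lfloor nt\rfloor)/\sqrt n$ converges in law to a centered Brownian motion $B'$. Moreover, $k(\lfloor nt\rfloor)/n\to t/\E\tau_1$ uniformly on $[0,1]$, and the last passage functional is continuous for the uniform norm. The theorem follows, with $B(t)=B'(t/\E\tau_1)$. The proof for $\log\|\Phi_t\|$, and hence for the displacement, is identical. \qed

\subsection{Proof of Theorem \ref{real}}

Consider the free group with basis $\{a_p,b_p\}_{p\in P}$. Let $\phi_p$ be the automorphism $a_p\mapsto a_pb_p$, $b_p\mapsto b_pa_pb_p$ that fixes the other letters. Its transition matrix on $\{a_p,b_p\}$ is positive, with leading eigenvalue $\omega=(3+\sqrt5)/2$. Let $\theta$ be the automorphism that fixes each $b_p$ and sends $a_p$ to $a_p\prod_{q\prec p}a_q$, for some fixed order of the factors.

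The convex cone generated by the matrices $vv^T$ with $v\in\mathbb{Z}^P$ is dense in the cone of positive semidefinite matrices, so it contains all positive definite ones. Write $(\log\omega)^{-2}\Sigma=\sum_ic_iv_iv_i^T$ with $c_i>0$. For a large integer $R$, let $v$ be equal to each of $\pm Rv_i$ with probability $c_i/2R^2$, and to $0$ otherwise. Adding a large constant integer to all coordinates of $v$ gives a bounded random vector $(k_p)$ of positive integers, with equal means and with covariance $(\log\omega)^{-2}\Sigma$. Let $\mu$ be the law of $\theta\circ\prod_p\phi_p^{k_p}$, and let $g=\prod_pa_p$.

All these automorphisms send positive words to positive words, so no cancellation occurs. Thus $\|\Phi_n(g)\|$ is computed by a product of nonnegative block triangular matrices, in which the block from $p$ to $q$ is nonzero exactly when $q\preceq p$. Expand this product according to the chain of blocks visited and the times of the jumps. There are polynomially many terms. Up to a bounded factor, each of them is $\omega$ raised to the sum of the exponents $k_p$ met along the way. Hence
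$$\log\|\Phi_n(g)\|=W_P(S;0,n)+O(\log n),$$
where $S$ is the random walk with steps $(k_p\log\omega)_{p\in P}$. Donsker's theorem concludes the proof. \qed

\end{document}
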